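\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{es}[teo]{Example}

\def\eps{\varepsilon}
\def\HH{{\mathcal H}}
\def\EE{{\mathcal E}}
\def\MM{{\mathcal M}}
\def\FF{{\mathcal F}}
\def\RR{{\mathcal R}}
\def\UU{{\mathcal U}}
\def\LL{{\mathcal L}}
\def\Cal{{\mathfrak c}}
\def\Ric{{\mathrm{Ric}}}
\def\ddb{i\partial\overline\partial}

\begin{document}

\title[Singular Perturbations of the K--Energy]{Singular Perturbations of the K--Energy and the Infimum of the Calabi Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb the K--energy of a compact K\"ahler manifold by a small higher order term in the scalar curvature, and we remove the perturbation through estimates independent of its size.\\
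We deduce that, in every K\"ahler class, the infimum of the Calabi functional over smooth metrics equals the steepest asymptotic rate of descent of the K--energy along geodesic rays. This is Donaldson's conjecture with rays in place of test configurations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A K\"ahler class may contain no metric of constant scalar curvature. One then asks how small the Calabi functional~\cite{calabi}, the $L^2$ deviation of the scalar curvature from its mean, can be made in that class. Donaldson~\cite{don05} bounded it from below by the normalized Futaki invariants of test configurations and conjectured that the bound is sharp; see~\cite{chen09} for the corresponding bound by geodesic rays and~\cite{his16} for other exponents.

The natural candidate for a minimizing family is the Calabi flow. Sz\'ekelyhidi proved the conjecture for toric manifolds assuming that this flow exists for all times~\cite{sz08}, and unconditionally for some ruled surfaces~\cite{sz09}. The closest general result is due to Xia~\cite{xia}. Using the weak flow of~\cite{streets,bdl}, he showed that the bound by geodesic rays is sharp if smooth metrics are replaced by singular potentials of finite energy, and the Calabi functional by the metric slope of the K--energy. Whether \emph{smooth} metrics reach the same value was left open and, to our knowledge, has remained so. It would follow from long time existence of the smooth flow, but according to the recent preprint~\cite{openai} the flow can become singular in finite time.

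We answer this question with an idea of De Giorgi~\cite{degiorgi}, carried out for mean curvature flow by Bellettini, Mantegazza and Novaga~\cite{bmn} (see also~\cite{mant}). One adds to the energy $\eps$ times a curvature integral strong enough to exclude singularities, and then looks for estimates which do not depend on $\eps$.

The setting is as follows. Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, and let $\HH$ be the set of smooth functions $\varphi$ with $\omega_\varphi=\omega+\ddb\varphi>0$. We set
$$
\mu_\varphi=\frac{\omega_\varphi^n}{\int_X\omega^n}\,,\qquad s_\varphi=S(\omega_\varphi)-\overline S\,,
$$
where $S$ is the scalar curvature and $\overline S$ is its mean. Let $\MM$ be the K--energy, with $\MM(0)=0$. For $q\geq1$, let $\RR^q$ be the set of geodesic rays $\ell=(\ell_t)_{t\geq0}$ issuing from $0$ in the finite energy space $(\EE^q,d_q)$, the constant ray included. The speed and the slope of a ray are
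$$
\Vert\ell\Vert_q=d_q(0,\ell_1)\,,\qquad \MM(\ell)=\lim_{t\to+\infty}\MM(\ell_t)/t\,.
$$

\begin{teo}\label{main}
Let $1<p\leq\infty$ and $1/p+1/q=1$. Then
\begin{equation}\label{formula}
\inf_{\varphi\in\HH}\Vert s_\varphi\Vert_{L^p(\mu_\varphi)}
=\max\bigl\{-\MM(\ell)\,:\,\ell\in\RR^q,\ \Vert\ell\Vert_q\leq1\bigr\}\,.
\end{equation}
The infimum does not change if $\varphi$ is required to be invariant under a given compact group of automorphisms of $X$ preserving $\omega$.
\end{teo}

For $p=2$ the right hand side is the number computed in~\cite{xia}, so there is no gap between smooth and singular metrics. The case $p=\infty$ gives a semistable counterpart of the existence theorem of Chen and Cheng~\cite{cc2}.

\begin{cor}\label{semistable}
The following conditions are equivalent.
\begin{enumerate}
\item The infimum of the Calabi functional in the class of $\omega$ is zero.
\item The class contains smooth metrics with $\max_X\vert S-\overline S\vert$ arbitrarily small.
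\item $\MM(\ell)\geq0$ for every $\ell\in\RR^1$.
\end{enumerate}
\end{cor}

\begin{es}
Let $X$ be a polarized toric manifold with polytope $\Pi$, and let $\LL(f)$ be the Futaki invariant of the test configuration defined by a rational piecewise linear convex function $f$ on $\Pi$. In this case we obtain
\begin{equation}\label{toricformula}
\inf_{\varphi\in\HH}\Vert s_\varphi\Vert_{L^2(\mu_\varphi)}=\sup\bigl\{-\LL(f)\,:\,\Vert f\Vert_{L^2(\Pi)}\leq1\bigr\}\,.
\end{equation}
This is Donaldson's conjecture in its original form, without the assumption on the flow made in~\cite{sz08}.
\end{es}

The perturbed functionals are
\begin{equation}\label{pert}
\MM_\eps(\varphi)=\MM(\varphi)+\eps\int_X\Bigl(\vert\nabla s_\varphi\vert^{4n}+\frac{1}{(K^2-s_\varphi^2)^{4n}}\Bigr)\,d\mu_\varphi\,.
\end{equation}
The last term keeps $\vert s_\varphi\vert$ below the constant $K$, which makes the a priori estimates of~\cite{cc1} available. The gradient term prevents $\vert s_\varphi\vert$ from touching $K$. Instead of running the gradient flow, we take a single implicit step, minimizing $\MM_\eps$ plus a multiple of a suitable distance from $0$.

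The main difficulty is to show that the artificial bound $K$ leaves no trace as $\eps\to0$. Up to small errors, a minimizer satisfies $s+Lw=V$. Here $L\geq0$ is the Lichnerowicz operator, $V$ is the gradient of the distance term, and $w$ is concentrated where $\vert s\vert$ is close to $K$, with the sign of $s$. Multiplying by $w$ suggests $\int_Xw(V-s)\,d\mu\geq0$, which forces $w=0$ if $\max\vert V\vert<K$. We therefore use a distance which is close to $d_q$ but Lipschitz with respect to $d_1$, so that $V$ is bounded.

We do not prove that, on a general polarized manifold, the rays in~\eqref{formula} can be replaced by algebraic test configurations. This is a separate approximation problem for the slope of the entropy, see~\cite{li}, and after Theorem~\ref{main} it is the part of Donaldson's original conjecture that we leave open.

Section~\ref{secnot} collects the results we use and states the key estimate, Theorem~\ref{key}. Section~\ref{sectoric} shows how it is applied in the simplest case, that of toric manifolds. In Sections~\ref{secgen},~\ref{secvar} and~\ref{seceps} we construct the minimizers, derive their equation and prove the $\eps$--independent estimates. Section~\ref{seclim} contains the passage to the limit and the proofs of Theorems~\ref{key} and~\ref{main}.

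Some further ingredients come from elsewhere. Minimizing under an artificial bound, and showing afterwards that the bound is inactive, is a classical device for scalar variational problems~\cite{hs}. The combination of a barrier with a H\"older estimate is used in second gradient elasticity~\cite{hk}. The construction of a ray as a limit of long segments follows~\cite{dh,xia}.

\section{Notation and Preliminaries}\label{secnot}

We assume $n\geq2$, since for $n=1$ there is a metric of constant curvature in every class. We fix $p,q$ as in Theorem~\ref{main} and a compact, possibly trivial, group $\Gamma$ of automorphisms preserving $\omega$. A superscript $\Gamma$ denotes the invariant elements of a set. We write
$$
\Cal=\inf_{\varphi\in\HH^\Gamma}\Vert s_\varphi\Vert_{L^p(\mu_\varphi)}\,.
$$

If $g_{k\bar l}$ are the components of $\omega_\varphi$, then $\Delta=g^{k\bar l}\partial_k\partial_{\bar l}$ and $S=g^{k\bar l}R_{k\bar l}$. Gradients and divergences refer to the Riemannian metric whose Laplace--Beltrami operator is $\Delta$. The norms $\Vert\cdot\Vert_r$ are taken in $L^r(\mu_\varphi)$ for the potential under consideration, while Sobolev and $C^k$ norms are taken with respect to $\omega$.

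On real functions we consider the operators
$$
P\psi=\Delta^2\psi+\langle\Ric,\ddb\psi\rangle\,,\qquad L\psi=P\psi+\langle\nabla s,\nabla\psi\rangle\,.
$$
When $\varphi$ varies in the direction $\psi$, the first variations of $s$, $\mu$ and $\MM$ are respectively $-P\psi$, $(\Delta\psi)\mu$ and $-\int_Xs\psi\,d\mu$. The operator $L$ is the real part of the Lichnerowicz operator. Hence it is symmetric and
\begin{equation}\label{lich}
\int_X\psi\,L\psi\,d\mu=\int_X\vert\nabla^{1,0}\nabla^{1,0}\psi\vert^2\,d\mu\geq0\,,
\end{equation}
see~\cite[Chapter~4]{szbook}.

The distance $d_r$, for $1\leq r<\infty$, is the path length distance on $\HH$ associated with the norms $\Vert\cdot\Vert_r$. For every integer $j\geq1$ we also set
$$
\chi_j(x)=\int_0^{\vert x\vert}\min\{t,j\}^{q-1}\,dt\,,\qquad
\Vert f\Vert_{(j)}=\inf\Bigl\{a>0:\int_X\chi_j(f/a)\,d\mu\leq\frac1q\Bigr\}\,,
$$
and we call $\delta_j$ the path length distance of these norms. The convex functions $\chi_j$ satisfy $\chi_j'(1)=1$ and $x\chi_j'(x)\leq q\chi_j(x)$, so they are admissible weights in the sense of~\cite{darvas}. They increase to $\vert x\vert^q/q$, and $\chi_j(x)\leq j^{q-1}\vert x\vert$. Together with Jensen's inequality this gives
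$$
\Vert f\Vert_1\leq\Vert f\Vert_{(j)}\leq\min\{\Vert f\Vert_q,\,qj^{q-1}\Vert f\Vert_1\}\,,
$$
and hence
\begin{equation}\label{distances}
d_1\leq\delta_j\leq\delta_{j+1}\,,\qquad \delta_j\leq\min\{d_q,\,qj^{q-1}d_1\}\,.
\end{equation}
In particular $\delta_j$ extends continuously to the $d_1$--completion of $\HH$.

\begin{prop}[\cite{chen00,darvas,bk}]\label{geo}
The completion of $(\HH,d_r)$ is the finite energy class $\EE^r\subset\EE^1$. Any two points of $\EE^1$ are joined by a finite energy geodesic, which depends monotonically on its endpoints. Moreover, the following hold.
\begin{enumerate}
\item This geodesic has constant speed for $d_1$ and for every $\delta_j$. If its endpoints are in $\EE^r$, it lies in $\EE^r$ and has constant speed for $d_r$.
\item If $(\ell_t)_{t\in[0,1]}$ has endpoints in $\HH$, then $\dot\ell_0$ is bounded, $d_r(\ell_0,\ell_1)=\Vert\dot\ell_0\Vert_r$ and $\delta_j(\ell_0,\ell_1)=\Vert\dot\ell_0\Vert_{(j)}$, the norms being taken at $\ell_0$.
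\item Every $u\in\EE^1$ is the limit of a decreasing sequence in $\HH$, and every such sequence converges to $u$ in $d_1$. If the sequence is $d_r$--bounded, then $u\in\EE^r$ and the convergence holds in $d_r$.
\end{enumerate}
\end{prop}

\begin{prop}[\cite{bb,bdl,bbegz}]\label{kenergy}
The K--energy extends to $\EE^1$, and on each $\EE^r$ it is the greatest $d_r$--lower semicontinuous extension of $\MM\vert_\HH$. Moreover, the following hold.
\begin{enumerate}
\item $\MM$ is convex along finite energy geodesics, and these depend continuously on their endpoints in $d_1$.
\item If $(\ell_t)_{t\in[0,1]}$ has endpoints in $\HH$, then $\MM(\ell_1)\geq\MM(\ell_0)-\int_Xs_{\ell_0}\dot\ell_0\,d\mu_{\ell_0}$.
\item The sets $\{d_1(0,\cdot)\leq A,\ \MM\leq A\}$ are $d_1$--compact. On each of them $\vert\sup_X\varphi\vert$ and the entropy $\int_X\log(\mu_\varphi/\mu_0)\,d\mu_\varphi$ are bounded.
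\end{enumerate}
\end{prop}

\begin{prop}[Chen--Cheng~\cite{cc1}]\label{cc}
For every $A>0$ and $r<\infty$ there is $C=C(X,\omega,A,r)$ with the following property. If $\varphi\in\HH$, and $\vert\sup_X\varphi\vert$, $\Vert s_\varphi\Vert_\infty$ and the entropy of $\varphi$ are at most $A$, then
$$
C^{-1}\omega\leq\omega_\varphi\leq C\omega\,,\qquad\Vert\varphi\Vert_{W^{4,r}}\leq C\,.
$$
\end{prop}

Propositions~\ref{geo}(2) and~\ref{kenergy}(2), with H\"older's inequality, give
\begin{equation}\label{easy}
\MM(u)\geq\MM(\varphi)-\Vert s_\varphi\Vert_p\,d_q(\varphi,u)
\end{equation}
for $\varphi,u\in\HH$. Since the right hand side is $d_q$--continuous in $u$, the inequality extends to $u\in\EE^q$. Our key estimate is a converse of~\eqref{easy}.

\begin{teo}\label{key}
Let $j\geq1$ and $\Lambda_0\geq0$. If $\MM+\Lambda_0\delta_j(0,\cdot)$ is bounded from below on $\HH^\Gamma$, then $\Cal\leq\Lambda_0$.
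\end{teo}

The proof occupies Sections~\ref{secgen}--\ref{seclim}. We will apply the theorem in the following form.

\begin{lemma}\label{far}
If $\Cal>0$, there are $\varphi_j\in\HH^\Gamma$ such that
$$
T_j=\delta_j(0,\varphi_j)\to+\infty\qquad\text{and}\qquad\MM(\varphi_j)\leq-(1-1/j)\,\Cal\,T_j\,.
$$
\end{lemma}
\begin{proof}
By Theorem~\ref{key} we can choose $\varphi_j$ with $\MM(\varphi_j)+(1-1/j)\Cal\,T_j\leq-j$. Inequality~\eqref{easy} for the exponents $(\infty,1)$ then gives $j\leq\Vert s_0\Vert_\infty\,d_1(0,\varphi_j)\leq\Vert s_0\Vert_\infty T_j$.
\end{proof}

\section{Toric Manifolds}\label{sectoric}

In this section $X$ is a polarized toric manifold, $\Gamma$ is the compact torus and $p=q=2$. Nothing here is used later.

We recall some facts from~\cite{guan,don02}. Let $dx$ be the Lebesgue measure on the polytope $\Pi$, normalized to have mass one. The Legendre transform associates with each $\varphi\in\HH^\Gamma$ a convex function $u$ on $\Pi$, and $u-u_0$ is smooth up to the boundary. It turns $\mu_\varphi$ into $dx$, $\dot\varphi$ into $-\dot u$, and geodesics into segments. Hence $\delta_j(0,\varphi)=\Vert u-u_0\Vert_{(j)}$, computed with respect to $dx$. For a suitable positive measure $d\sigma$ on $\partial\Pi$, set
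$$
\LL(f)=\int_{\partial\Pi}f\,d\sigma-\overline S\int_\Pi f\,dx\,.
$$
Then, for every $f$ smooth up to the boundary,
\begin{equation}\label{toricid}
\MM(\varphi)=\LL(u-u_0)-\int_\Pi\log\frac{\det D^2u}{\det D^2u_0}\,dx\,,\qquad
\int_\Pi u^{kl}f_{kl}\,dx=\LL(f)-\int_\Pi s_\varphi f\,dx\,.
\end{equation}

\begin{prop}\label{toric}
The number $\Cal$ equals the right hand side of~\eqref{toricformula}.
\end{prop}
\begin{proof}
The second identity in~\eqref{toricid} gives $-\LL(f)\leq\Vert s_\varphi\Vert_2\Vert f\Vert_2$ for smooth convex $f$, and by approximation for piecewise linear convex $f$. So we may assume $\Cal>0$, and we have to find functions $f$ which almost realize this value.

Let $u_j$ correspond to the potentials of Lemma~\ref{far}, and set $h_j=(u_j-u_0)/T_j$. As $\int_\Pi\chi_j(h_j)\,dx\leq1/2$, we have $\Vert h_j\Vert_1\leq1$ and
$$
\int_{\{\vert h_j\vert\geq k\}}\vert h_j\vert\,dx\leq1/k\qquad\text{for $j\geq k$.}
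$$
Thus the convex functions $f_j=u_j/T_j$ are uniformly integrable. A subsequence converges, locally uniformly in the interior and in $L^1$, to a convex function $f$. By Fatou's lemma $\Vert f\Vert_2\leq1$.

For positive definite matrices $A,B$ and $0<a<1$ we have
$$
-\log\det(A^{-1}B)\geq n\log a+n-a\operatorname{tr}(A^{-1}B)\,.
$$
With $A=D^2u_0$ and $B=D^2u_j$, formulas~\eqref{toricid} yield
$$
\MM(\varphi_j)/T_j\geq(1-a)\LL(h_j)-a\Vert s_0\Vert_\infty-C_a/T_j\,.
$$
Letting $j\to\infty$ and then $a\to0$, we get $\limsup_j\LL(f_j)\leq-\Cal$.

Choose a dense sequence of interior points where $f$ is differentiable, and let $g_k$ be the maximum of the tangent planes of $f$ at the first $k$ of them. The tangent planes of $f_j$ at these points converge to those of $f$, so $g_k\leq f_j+o(1)$ on the whole of $\overline\Pi$. Therefore
$$
\LL(g_k)\leq-\Cal+\overline S\int_\Pi(f-g_k)\,dx\,.
$$
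Since $g_k$ increases to $f$ in $L^2$, it remains only to approximate the coefficients of $g_k$ by rational numbers and to normalize.
\end{proof}

Formula~\eqref{toricformula} follows from this proposition and the last assertion of Theorem~\ref{main}.

\section{The General Case}\label{secgen}

From now on $j$ and $\Lambda_0$ are as in Theorem~\ref{key}, and $\delta(\varphi)=\delta_j(0,\varphi)$. We fix constants
$$
\Lambda>\Lambda_0\,,\qquad K_0=qj^{q-1}\Lambda\,,\qquad K>\max\{K_0,\Vert s_0\Vert_\infty\}\,,\qquad m=4n\,,
$$
and we denote by $m'$ the exponent conjugate to $m$. Since $X$ has real dimension $2n$, we have $W^{1,m}\subset C^{1/2}$. Hence
$$
\UU=\{\varphi\in W^{5,m}\,:\,\omega_\varphi>0,\ \max\nolimits_X\vert s_\varphi\vert<K\}
$$
is an open subset of $W^{5,m}$ containing $0$. For $\varphi\in\UU$ and $\sigma\in W^{1,m}$ with $\max\vert\sigma\vert<K$, we set
$$
\Psi_\varphi(\sigma)=\int_X\bigl(\vert\nabla\sigma\vert^m+(K^2-\sigma^2)^{-m}\bigr)\,d\mu_\varphi\,,\qquad\FF(\varphi)=\Psi_\varphi(s_\varphi)\,.
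$$
The functional $\Psi_\varphi$ is convex, and $\MM_\eps=\MM+\eps\FF$ is the functional~\eqref{pert}. It is of class $C^1$ on $\UU$.

Smooth potentials are dense in $\UU$ and in $\UU^\Gamma$, and $\MM$, $\delta$ and the entropy are continuous under $C^2$ convergence to a K\"ahler potential. So Proposition~\ref{cc} holds in $\UU$, and the hypothesis of Theorem~\ref{key} holds in $\UU^\Gamma$.

\begin{lemma}\label{uniform}
For every $r<\infty$ there is $C_r$ such that every $\varphi\in\UU^\Gamma$ with $\MM(\varphi)+\Lambda\delta(\varphi)\leq\FF(0)+1$ satisfies
\begin{equation}\label{bounds}
C_r^{-1}\omega\leq\omega_\varphi\leq C_r\omega\,,\qquad\Vert\varphi\Vert_{W^{4,r}}\leq C_r\,.
\end{equation}
\end{lemma}
\begin{proof}
As $\MM+\Lambda\delta\geq(\Lambda-\Lambda_0)\delta-C$ and $d_1\leq\delta_j$, both $d_1(0,\varphi)$ and $\MM(\varphi)$ are bounded from above. Since $\vert s_\varphi\vert<K$, we conclude by Propositions~\ref{kenergy}(3) and~\ref{cc}.
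\end{proof}

\begin{prop}\label{exist}
For every $\eps\in(0,1)$ the functional $\MM_\eps+\Lambda\delta$ has a minimizer $\varphi_\eps$ in $\UU^\Gamma$. The potentials $\varphi_\eps$ satisfy~\eqref{bounds}, and
\begin{equation}\label{eta}
\eta_\eps:=\eps\FF(\varphi_\eps)\to0\qquad\text{as $\eps\to0$.}
\end{equation}
\end{prop}
\begin{proof}
Fix $\eps$. Comparing with $\varphi=0$, we may assume that a minimizing sequence satisfies~\eqref{bounds} and that $\FF$ is bounded along it. Then $s$ is bounded in $W^{1,m}$, hence in $C^{1/2}$.

If $a=K-\vert s(x_0)\vert$ at some point $x_0$, then $K^2-s^2\leq C(a+\operatorname{dist}(\cdot,x_0)^{1/2})$. Consequently
$$
\FF\geq c\int_X\bigl(a+\operatorname{dist}(\cdot,x_0)^{1/2}\bigr)^{-4n}\,d\mu_0\,.
$$
This integral diverges as $a\to0$, so $K-\vert s\vert$ stays bounded away from zero along the sequence.

The function $h=\log(\omega_\varphi^n/\omega^n)$ solves $\Delta h=\operatorname{tr}_{\omega_\varphi}\Ric(\omega)-S$, and the coefficients of $\Delta$ are bounded in $W^{2,r}$ for every $r<\infty$. Hence $h$ is bounded in $W^{3,m}$. Differentiating the definition of $h$ in a chart, we see that $\Delta(\partial\varphi)$ is bounded in $W^{2,m}$, so $\varphi$ is bounded in $W^{5,m}$.

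A subsequence then converges weakly in $W^{5,m}$ and strongly in $C^4$ to an element of $\UU^\Gamma$. Under this convergence $\MM$ and $\delta$ are continuous and $\FF$ is lower semicontinuous, so the limit is a minimizer.

Finally, let $I_\eps$ be the minimum and let $I_0$ be the infimum of $\MM+\Lambda\delta$ on $\UU^\Gamma$, which is finite. Since $\FF$ is finite on $\UU$, we have $I_\eps\to I_0$. On the other hand $\eps\FF(\varphi_\eps)\leq I_\eps-I_0$, which gives~\eqref{eta}.
\end{proof}

\section{Variation of Geometric Quantities}\label{secvar}

In this section and in the next one all geometric objects refer to $\varphi_\eps$, and we omit the index $\eps$. Constants denoted by $C$ do not depend on $\eps$, while those denoted by $C_\eps$ may.

\begin{lemma}\label{lemV}
There is $V\in L^\infty$ such that $d\MM_\eps(\psi)=-\int_XV\psi\,d\mu$ for all $\psi\in W^{5,m}$, and
\begin{equation}\label{Vbounds}
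\Vert V\Vert_p\leq\Lambda\,,\qquad\Vert V\Vert_\infty\leq K_0\,.
\end{equation}
\end{lemma}
\begin{proof}
Measuring the length of the affine segment, we get $d_r(\varphi,\varphi+\tau\psi)\leq\vert\tau\vert(\Vert\psi\Vert_r+o(1))$ as $\tau\to0$. By minimality, the triangle inequality for $\delta_j$ and~\eqref{distances},
$$
\vert d\MM_\eps(\psi)\vert\leq\min\{\Lambda\Vert\psi\Vert_q,\,K_0\Vert\psi\Vert_1\}
$$
for every invariant $\psi$. Averaging over $\Gamma$ leaves the left hand side unchanged and does not increase the norms, so the inequality holds for every $\psi$. The statement follows by duality.
\end{proof}

Let $w$ be $\eps$ times the differential of $\Psi_\varphi$ at $s$. It is a bounded linear functional on $W^{1,m}$, and by convexity
\begin{equation}\label{convex}
w(\sigma-s)\leq\eps\Psi_\varphi(\sigma)-\eps\Psi_\varphi(s)\qquad\text{if $\sigma\in W^{1,m}$ and $\max\vert\sigma\vert<K$.}
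\end{equation}
The variation of $\eps\FF$ in the direction $\psi$ has two parts. The variation of $s$ contributes $-w(P\psi)$. The variations of the metric and of the measure contribute at most $C\eta\Vert\psi\Vert_{C^2}$ in absolute value. Therefore
\begin{equation}\label{EL1}
\Bigl\vert\int_X(V-s)\psi\,d\mu-w(P\psi)\Bigr\vert\leq C\eta\Vert\psi\Vert_{C^2}\qquad\text{for all $\psi\in W^{5,m}$.}
\end{equation}

\begin{lemma}\label{lemw}
The functional $w$ is represented by a function $w\in L^{m'}(\mu)$. For every $C^1$ vector field $Y$,
\begin{equation}\label{stress}
\Bigl\vert\int_Xw\,\langle\nabla s,Y\rangle\,d\mu\Bigr\vert\leq C\eta\Vert Y\Vert_{C^1}\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma\in W^{1,m}$ have mean zero. As the metric is in $W^{3,m}$, solving two Poisson equations we find $\psi\in W^{5,m}$ with $\Delta^2\psi=\sigma$ and $\Vert\psi\Vert_{W^{4,m}}\leq C_\eps\Vert\sigma\Vert_m$. Since $\Ric$ belongs to the algebra $W^{1,m}$, inequality~\eqref{EL1} gives
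$$
\vert w(\sigma)\vert\leq\vert w(P\psi)\vert+\vert w(\langle\Ric,\ddb\psi\rangle)\vert\leq C_\eps\Vert\psi\Vert_{W^{3,m}}\leq C_\eps\Vert\sigma\Vert_m\,.
$$
As $w(1)$ is finite, $w$ is bounded on $L^m$. This proves the first claim.

Let $\vartheta_\tau$ be the flow of $Y$. By~\eqref{bounds} the metrics are bounded in $C^1$, so a change of variables gives
$$
\Psi_\varphi(s\circ\vartheta_\tau)\leq\bigl(1+C\vert\tau\vert\,\Vert Y\Vert_{C^1}+o(\tau)\bigr)\Psi_\varphi(s)\,.
$$
By~\eqref{convex}, it follows that
$$
\int_Xw\,(s\circ\vartheta_\tau-s)\,d\mu\leq C\eta\vert\tau\vert\,\Vert Y\Vert_{C^1}+o(\tau)\,.
$$
Moreover $(s\circ\vartheta_\tau-s)/\tau\to\langle\nabla s,Y\rangle$ in $L^m$. Letting $\tau\to0$ from both sides, we get~\eqref{stress}.
\end{proof}

Taking $Y=\nabla\psi$, we can replace $P$ by the symmetric operator $L$ in~\eqref{EL1}. All the terms are then continuous in $W^{4,m}$, and by density we obtain the following form of the equation.

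\begin{prop}\label{EL}
For every $\psi\in W^{4,m}$,
$$
\int_X(V-s)\psi\,d\mu=\int_Xw\,L\psi\,d\mu+Q(\psi)\,,
$$
where $Q$ is linear and $\vert Q(\psi)\vert\leq C\eta\Vert\psi\Vert_{C^2}$.
\end{prop}

\section{$\eps$--Independent Estimates}\label{seceps}

The operator $L$ contains $\nabla s$, for which we have no uniform bound. This is harmless because the term can be written in divergence form.

\begin{lemma}\label{resolvent}
For $2\leq r\leq m$ the operator $1+L:W^{4,r}\to L^r$ is an isomorphism. Its inverse $R$ satisfies
\begin{equation}\label{R1}
\Vert R\sigma\Vert_{W^{3,r}}\leq C\Vert\sigma\Vert_r\,.
\end{equation}
Moreover, $R$ extends to $L^{m'}$ as the adjoint of $R\vert_{L^m}$, and
\begin{equation}\label{R2}
\Vert R\sigma\Vert_{C^2}\leq C\Vert\sigma\Vert_m\,,\qquad
\Vert R\sigma\Vert_{m'}+\Vert R^n\sigma\Vert_2\leq C\Vert\sigma\Vert_{m'}\,.
\end{equation}
\end{lemma}
\begin{proof}
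For fixed $\eps$ the metric is of class $C^2$ and $\nabla s\in L^m$. So $1+L$ is a compact perturbation of $\Delta^2$, and it is Fredholm of index zero. The symmetry of $L$ and~\eqref{lich} hold on $W^{4,2}$ by approximation. Hence $1+L$ is an isomorphism, and $R$ is self--adjoint on $L^2$ with norm at most one.

To get a uniform bound, we write
$$
\Delta(\Delta\psi)=L\psi-\langle\Ric,\ddb\psi\rangle+s\,\Delta\psi-\operatorname{div}(s\nabla\psi)\,.
$$
By~\eqref{bounds}, the metrics are bounded in $C^{1,1/2}$ and $\Ric$ is bounded in every $L^a$ with $a<\infty$. Also $\vert s\vert<K$. Choose $\tilde r>r$ such that $W^{3,r}$ embeds compactly in $W^{2,\tilde r}$. We apply the $W^{1,r}$ estimate for equations in divergence form to $\Delta\psi$, and then the $W^{3,r}$ estimate for $\Delta$ to $\psi$. This gives
$$
\Vert\psi\Vert_{W^{3,r}}\leq C\bigl(\Vert L\psi\Vert_r+\Vert\psi\Vert_{W^{2,\tilde r}}\bigr)\,.
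$$
By interpolation, the last norm can be replaced with $\Vert\psi\Vert_2$. For $\psi=R\sigma$ we have $L\psi=\sigma-\psi$ and $\Vert\psi\Vert_2\leq\Vert\sigma\Vert_2$, and one more interpolation yields~\eqref{R1}.

The first bound in~\eqref{R2} follows from $W^{3,m}\subset C^2$. By~\eqref{R1} and the Sobolev embedding, each application of $R$ lowers $1/r$ by at least $1/(2n)$, until $r=m$ is reached. Hence $R:L^m\to L^m$ and $R^n:L^2\to L^m$ are uniformly bounded. The remaining bounds in~\eqref{R2} are the dual ones.
\end{proof}

We would like to test the equation with $w$, but $w$ is not known to be regular enough. We first remove from it a small singular part.

\begin{prop}\label{propz}
There is $z\in W^{4,2}$ such that
\begin{equation}\label{zeq}
\Vert z-w\Vert_{m'}\leq C\eta\,,\qquad\Vert Lz-(V-s)\Vert_2\leq C\eta\,,\qquad\Vert z\Vert_{W^{3,2}}\leq C(1+\Vert z\Vert_2)\,.
\end{equation}
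Moreover, for every smooth $\sigma$ with $\max\vert\sigma\vert<K$,
\begin{equation}\label{zsign}
\int_Xz\,(\sigma-s)\,d\mu\leq\eps\Psi_\varphi(\sigma)+C\eta\,.
\end{equation}
\end{prop}
\begin{proof}
By~\eqref{R2}, the functional $\sigma\mapsto Q(R\sigma)$ on $L^m$ is represented by a function $\rho$ with $\Vert\rho\Vert_{m'}\leq C\eta$. We use Proposition~\ref{EL} with $\psi=R\sigma$, for which $L\psi=\sigma-R\sigma$. As $\sigma\in L^m$ is arbitrary, we obtain
$$
w-Rw=R(V-s)-\rho\qquad\text{in $L^{m'}$.}
$$
Set
$$
z=w+\rho+R\rho+\dots+R^n\rho\,,\qquad f=V-s-R^n\rho\,.
$$
By~\eqref{R2}, $\Vert z-w\Vert_{m'}\leq C\eta$ and $\Vert R^n\rho\Vert_2\leq C\eta$. In particular $f$ is bounded in $L^2$. The sum telescopes, giving $z-Rz=Rf$.

Iterating this identity, we get $z=R^nz+(R+\dots+R^n)f$, which belongs to $L^2$. Then $z=R(z+f)$ belongs to $W^{4,2}$ and $Lz=f$. The last bound in~\eqref{zeq} is~\eqref{R1} with $r=2$. Finally,~\eqref{zsign} follows from~\eqref{convex}, since $\vert\sigma-s\vert\leq2K$ and $\Vert z-w\Vert_1\leq C\eta$.
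\end{proof}

\section{Convergence to a Metric of Bounded Scalar Curvature}\label{seclim}

We restore the index $\eps$. By~\eqref{bounds} and~\eqref{Vbounds} we can choose a sequence $\eps\to0$ along which
\begin{itemize}
\item $\varphi_\eps$ converges to an invariant potential $\varphi$, in $C^3$ and weakly in $W^{4,r}$ for every $r<\infty$, with $\omega_\varphi>0$;
\item $V_\eps$ converges weakly$^*$ in $L^\infty$ to a function $V$.
\end{itemize}
The densities of the measures $\mu_\eps$ converge uniformly to that of $\mu=\mu_\varphi$, so $V$ satisfies~\eqref{Vbounds}. The scalar curvature is affine in the fourth derivatives of the potential, with coefficients depending on the derivatives of lower order. Hence $s_\eps\to s=s_\varphi$ weakly$^*$ in $L^\infty$.

\begin{prop}\label{limit}
We have $s=V$. In particular $\Vert s_\varphi\Vert_p\leq\Lambda$.
\end{prop}
\begin{proof}
Let $\theta_\eps=1/(1+\Vert z_\eps\Vert_2)$ and $y_\eps=\theta_\eps z_\eps$. By~\eqref{zeq} the functions $y_\eps$ are bounded in $W^{3,2}$. Passing to a subsequence, $y_\eps\to y$ strongly in $L^2$.

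Multiply~\eqref{zsign} by $\theta_\eps\leq1$ and let $\eps\to0$. For fixed $\sigma$ the numbers $\Psi_{\varphi_\eps}(\sigma)$ are bounded, so by~\eqref{eta} we get $\int_Xy(\sigma-s)\,d\mu\leq0$. Taking the supremum over $\sigma$,
\begin{equation}\label{one}
K\Vert y\Vert_1\leq\int_Xys\,d\mu\,.
\end{equation}
On the other hand, $\int_Xy_\eps L_\eps z_\eps\,d\mu_\eps\geq0$ by~\eqref{lich}. By~\eqref{zeq}, in the limit this becomes $\int_Xy(V-s)\,d\mu\geq0$. Hence
\begin{equation}\label{two}
\int_Xys\,d\mu\leq\int_XyV\,d\mu\leq K_0\Vert y\Vert_1\,.
\end{equation}
Since $K>K_0$, inequalities~\eqref{one} and~\eqref{two} force $y=0$. As $\Vert y_\eps\Vert_2=\Vert z_\eps\Vert_2/(1+\Vert z_\eps\Vert_2)$, we conclude that $\Vert z_\eps\Vert_2\to0$.

Now let $\psi$ be smooth. The Cauchy--Schwarz inequality for the nonnegative form~\eqref{lich} gives
$$
\Bigl(\int_X\psi\,L_\eps z_\eps\,d\mu_\eps\Bigr)^2\leq\int_X\psi\,L_\eps\psi\,d\mu_\eps\int_Xz_\eps L_\eps z_\eps\,d\mu_\eps\leq C\Vert\psi\Vert_{C^2}^2\Vert z_\eps\Vert_2\to0\,.
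$$
By~\eqref{zeq} again, $\int_X\psi(V-s)\,d\mu=0$ for every smooth $\psi$.
\end{proof}

\begin{lemma}\label{smooth}
There are $\phi_k\in\HH^\Gamma$ with $\limsup_k\Vert s_{\phi_k}\Vert_{L^p(\mu_{\phi_k})}\leq\Vert s_\varphi\Vert_{L^p(\mu_\varphi)}$.
\end{lemma}
\begin{proof}
For $c>0$, the map $\phi\mapsto c\phi-s_\phi$ is of class $C^1$ from a neighborhood of $\varphi$ in $(W^{4,m})^\Gamma$ to $(L^m)^\Gamma$. Its differential at $\varphi$ is $c+P$, a compact perturbation of $\Delta^2$. As $\Ric\in L^r$ for all $r<\infty$, H\"older's inequality and interpolation give
$$
\Bigl\vert\int_X\psi\,\langle\Ric,\ddb\psi\rangle\,d\mu\Bigr\vert\leq\frac12\Vert\Delta\psi\Vert_2^2+C\Vert\psi\Vert_2^2\,.
$$
So for large $c$ the differential is injective, hence an isomorphism.

Using the heat semigroup of $\omega$, choose smooth invariant functions $a_k$ and $\sigma_k$ such that $a_k\to\varphi$ uniformly, $\sigma_k\to s_\varphi$ in every $L^r$ with $r<\infty$, and $\vert\sigma_k\vert\leq\Vert s_\varphi\Vert_\infty$. By the inverse function theorem, for large $k$ there are invariant $\phi_k$, converging to $\varphi$ in $W^{4,m}$, with
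$$
s_{\phi_k}=\sigma_k+c(\phi_k-a_k)\,.
$$
The last term tends to zero uniformly, which gives the stated inequality, also for $p=\infty$.

If $\phi_k\in C^{l,1/2}$ with $l\geq3$, then $h=\log(\omega_{\phi_k}^n/\omega^n)$ solves an equation $\Delta h=\operatorname{tr}_{\omega_{\phi_k}}\Ric(\omega)-S$ with coefficients and right hand side in $C^{l-2,1/2}$. By Schauder theory $h\in C^{l,1/2}$, and then $\phi_k\in C^{l+2,1/2}$. Since $W^{4,m}\subset C^{3,1/2}$, the potentials $\phi_k$ are smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Proposition~\ref{limit} and Lemma~\ref{smooth} show that $\Cal\leq\Lambda$, and $\Lambda>\Lambda_0$ was arbitrary.
\end{proof}

It remains to recover the distance $d_q$ from the distances $\delta_j$.

\begin{lemma}\label{recover}
If $u\in\EE^1$ and $\delta_j(0,u)\leq t$ for every $j$, where $t>0$, then $u\in\EE^q$ and $d_q(0,u)\leq t$.
\end{lemma}
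\begin{proof}
Let $u_k\in\HH$ decrease to $u$, and let $v_k$ be the initial velocity of the geodesic from $0$ to $u_k$, parametrized on $[0,1]$. By Proposition~\ref{geo}, the functions $v_k$ decrease and $\Vert v_k\Vert_1=d_1(0,u_k)$ is bounded. So they converge in $L^1(\mu_0)$ to a function $v$. As $\Vert\cdot\Vert_{(j)}$ and $\delta_j$ are continuous with respect to $\Vert\cdot\Vert_1$ and $d_1$,
$$
\Vert v\Vert_{(j)}=\lim_k\Vert v_k\Vert_{(j)}=\lim_k\delta_j(0,u_k)=\delta_j(0,u)\leq t\,.
$$
Thus $\int_X\chi_j(v/t)\,d\mu_0\leq1/q$ for all $j$, and $\Vert v\Vert_q\leq t$ by monotone convergence. Since $v\leq v_k\leq v_1$, we get $d_q(0,u_k)=\Vert v_k\Vert_q\to\Vert v\Vert_q$. The claim follows from Proposition~\ref{geo}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varphi\in\HH$ and $\ell\in\RR^q$ with $\Vert\ell\Vert_q\leq1$. By~\eqref{easy},
$$
\MM(\ell_t)\geq\MM(\varphi)-\Vert s_\varphi\Vert_p\bigl(d_q(\varphi,0)+t\bigr)\,.
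$$
Therefore
$$
-\MM(\ell)\leq\inf_{\varphi\in\HH}\Vert s_\varphi\Vert_p\leq\Cal\,.
$$
Both assertions of the theorem follow if we find such a ray with $-\MM(\ell)\geq\Cal$. If $\Cal=0$, we take the constant ray.

If $\Cal>0$, let $\varphi_j$ and $T_j$ be as in Lemma~\ref{far}, and let $\ell^j:[0,T_j]\to\EE^1$ be the geodesic from $0$ to $\varphi_j$. It has unit speed for $\delta_j$. By~\eqref{distances} it is $1$--Lipschitz for $d_1$, and by the convexity of $\MM$,
$$
\MM(\ell^j_t)\leq-(1-1/j)\,\Cal\,t\,,\qquad\delta_k(0,\ell^j_t)\leq t\quad\text{for $k\leq j$.}
$$
By Proposition~\ref{kenergy}(3) and the Ascoli--Arzel\`a theorem, a subsequence converges in $d_1$, locally uniformly in $t$, to a curve $\ell:[0,+\infty)\to\EE^1$. This curve is a geodesic ray by Proposition~\ref{kenergy}(1).

Lower semicontinuity gives $\MM(\ell_t)\leq-\Cal\,t$, and the $d_1$--continuity of $\delta_k$ gives $\delta_k(0,\ell_t)\leq t$ for every $k$. By Lemma~\ref{recover}, $\ell\in\RR^q$ and $\Vert\ell\Vert_q\leq1$. This is the required ray.
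\end{proof}

\begin{proof}[Proof of Corollary~\ref{semistable}]
The equivalence of (2) and (3) is Theorem~\ref{main} with $p=\infty$, and (2) clearly implies (1). If (1) holds, then $\MM(\ell)\geq0$ on $\RR^2$ by Theorem~\ref{main} with $p=2$. By a theorem of Darvas and Lu~\cite{dl}, for every $\ell\in\RR^1$ with finite slope there are rays $\ell^k$ of bounded potentials with $\MM(\ell^k)\to\MM(\ell)$. These rays belong to $\RR^2$, and (3) follows.
\end{proof}

\end{document}
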